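\documentclass{article}
\usepackage[top=1in,bottom=1.1in,left=1in,right=1in]{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Lipschitz Extension Modulus of the Space of\\ Positive Definite Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the loss in the Lipschitz constant that is needed to extend Banach space valued mappings from subsets of the symmetric space $GL_n(\R)/O(n)$. It lies between $cn^{3/2}/\log n$ and $Cn^{3/2}\log n$. It therefore grows like the power $3/4$ of the dimension, whereas in Euclidean spaces the square root of the dimension always suffices. The upper bound is attained by an extension operator which is linear, is nonexpansive for the supremum distance and respects closed convex hulls. The lower bound, which is the main result, holds for individual extensions. We also show that a loss of $c\sqrt n/\log n$ is unavoidable even for mappings with values in a Hilbert space.
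\end{abstract}

\section{Introduction}

By Kirszbraun's theorem \cite{Kir34}, a Lipschitz mapping from a subset of a Euclidean space to a Euclidean space can be extended without increasing its Lipschitz constant. Lang and Schroeder \cite{LanSch97} showed that this is a matter of curvature: for $\kappa\le0$, nonexpansive mappings extend whenever the source has curvature at least $\kappa$ and the target is a complete CAT$(\kappa)$ space. One may then ask how well the extension can depend on the data. Following the work of Kopeck\'a \cite{Kop12} in Hilbert spaces, Esp\'inola and Nicolae \cite{EspNic15} obtained continuous extension operators in the setting of Lang and Schroeder, with values in the closed convex hull of the original image. For hyperconvex targets they obtained nonexpansive operators.

If the curvature bounds do not match, or if one wants a linear operator, the Lipschitz constant has to be allowed to grow. The loss is measured by the Lipschitz extension modulus $\ee(X)$, the least factor that works for all subsets of $X$ and all Banach space targets. Johnson, Lindenstrauss and Schechtman \cite{JohLinSch86} proved that $\ee(X)\le CN$ for $N$-dimensional normed spaces, and Lee and Naor \cite{LeeNao05} gave a general method for upper bounds based on random partitions. Linear extension operators were studied systematically by Brudnyi and Brudnyi \cite{BruBru07}. Matching lower bounds are scarce. Naor \cite{Nao24} proved that $\ee(\ell_\infty^N)$ has order $\sqrt N$, but for the Euclidean space $\ell_2^N$ the published bounds are $cN^{1/4}$ \cite{MenNao13} and $C\sqrt N$ \cite{LeeNao05}.

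We study this problem for the space $\PP_n=GL_n(\R)/O(n)$ of positive definite matrices. It is a basic example of a nonpositively curved manifold, and every irreducible symmetric space of noncompact type is, up to scale, totally geodesic in some $\PP_n$. The results of Lang and Schlichenmaier \cite{LanSch05} imply that $\ee(\PP_n)$ is finite. The Euclidean lower bound, applied in a tangent space, has order $\sqrt n$. We prove that
\[
c\,\frac{n^{3/2}}{\log n}\le \ee(\PP_n)\le C\,n^{3/2}\log n .
\]
Since $\dim\PP_n=n(n+1)/2$, the lower bound exceeds the Euclidean upper bound by a power of the dimension. It also shows that, on $\PP_n$, asking for a linear and nonexpansive dependence on the data costs at most a factor $C\log^2 n$ more than asking that extensions exist. We do not close this logarithmic gap, and our method gives no information on $\ee(\ell_2^N)$.

Section \ref{sect-upper} contains the construction of the extension operator. In Section \ref{sect-transfer} we show that extension theorems on $\PP_n$ pass to certain distances on finite graphs. Section \ref{sect-lower} uses this to prove the lower bound, and Section \ref{sect-hilbert} treats Hilbert space targets.

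Several ingredients come from earlier work. Graphs with a pendant terminal at each vertex were used for lower bounds on Lipschitz extension by Naor and Rabani \cite{NaoRab17}, following the literature on the $0$-extension problem. Graphs with edges of several lengths appear in the work of Schwartz and Tur \cite{SchTur21} and of Chen and Zhu \cite{CheZhu26} on that problem. Homology covers modulo $2$ were used in metric geometry by Arzhantseva, Guentner and \v Spakula \cite{ArzGueSpa12} and by Ostrovskii \cite{Ost12}. Our computation of minors is the usual one in the theory of total positivity \cite{FomZel00}.

\section{Preliminaries}\label{sect-prelim}

Throughout, $n\ge2$, and $c,C$ are positive absolute constants which may change from line to line. We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix, and $E_{i,j}$ for the matrix units.

For metric spaces $X$ and $Y$, let $\ee(X,Y)$ be the infimum of those $K$ for which every Lipschitz mapping $f:A\to Y$, with $\emptyset\ne A\subseteq X$, has an extension $F:X\to Y$ with $\Lip(F)\le K\Lip(f)$. Then $\ee(X)$ is the supremum of $\ee(X,Z)$ over all Banach spaces $Z$.

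We identify $\PP_n$ with the group of upper triangular matrices with positive diagonal, through $b\mapsto bb^T$. If $s_1(g)\ge\dots\ge s_n(g)$ are the singular values of $g$, the distance is
\[
d(a,b)=\Big(\sum_{i=1}^n\log^2 s_i(a^{-1}b)\Big)^{1/2}.
\]
Up to a factor $2$, this is the usual Riemannian distance (see \cite[Chapter II.10]{BriHae99}). It is invariant under left multiplication. If $\gamma$ is a smooth curve and $Y=\gamma^{-1}\gamma'$, then $Y$ is upper triangular and the speed of $\gamma$ is $|Y+Y^T|/2\ge|Y|/\sqrt2$. If $U-I$ has operator norm at most $1/2$, then $d(I,U)\le2|U-I|$.

Let $\mathcal U$ be the nilpotent group of upper triangular $n\times n$ matrices over the polynomial ring $\R[t]$ with ones on the diagonal. For $g\in\mathcal U$ let $m_q(g)$ be the largest degree of a $q\times q$ minor of $g$, with $m_0(g)=0$. The product $s_1\cdots s_q$ is the norm of the $q$-th exterior power, so $\log s_q(g(t))/\log t\to m_q(g)-m_{q-1}(g)$ as $t\to\infty$. Hence
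\[
\ell(g):=\lim_{t\to\infty}\frac{d(I,g(t))}{\log t}=\Big(\sum_{q=1}^n\big(m_q(g)-m_{q-1}(g)\big)^2\Big)^{1/2},
\]
and $\ell(g^{-1}g')$ is a pseudometric on $\mathcal U$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-minor}
\ell(g)\ge m_q(g)/\sqrt q\qquad(1\le q\le n).
\end{equation}
The numbers $m_q-m_{q-1}$ are nonincreasing and have sum $0$. The majorization inequality for convex functions therefore gives
\begin{equation}\label{eq-major}
m_q(g)\ge m_q(g')\ \text{ for all } q\quad\Longrightarrow\quad \ell(g)\ge\ell(g').
\end{equation}

All graphs are finite, simple and connected unless stated otherwise. Sets of edges and of vertices are added modulo $2$, and $\partial S$ is the set of vertices that meet an odd number of edges of $S$. Fix a vertex $o$ of a graph $H$. The {\it homology cover} $\widehat H$ has as vertices the pairs $(v,S)$ with $S\subseteq E(H)$ and $\partial S=o+v$. For each edge $e=vv'$ of $H$, the vertex $(v,S)$ is joined to $(v',S+e)$. The mapping $y=(v,S)\mapsto\bar y=v$ is a covering. For $y=(v,S)$ and $y'=(v',S')$ we put $S(y,y')=S+S'$. This is the set of edges used an odd number of times by the projection of any walk from $y$ to $y'$. In particular,
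\[
S(y,y'')=S(y,y')+S(y',y''),\qquad \partial S(y,y')=\bar y+\bar y',
\]
and $S(y,y')$ contains a path from $\bar y$ to $\bar y'$.

\section{A linear and nonexpansive extension operator}\label{sect-upper}

As in \cite{JohLinSch86}, the operator is obtained by averaging with respect to measures that vary slowly in total variation.

\begin{lemma}\label{lemma-kernel}
For every $r>0$ there are probability measures $\mu_x$, $x\in\PP_n$, such that $\mu_x$ is supported in the ball $B(x,r)$ and
\[
\|\mu_x-\mu_y\|_{TV}\le Cn^{3/2}\log n\;\frac{d(x,y)}r .
\]
\end{lemma}

\begin{proof}
Let $\lambda>0$, $w=\lceil(\log n)/\lambda\rceil$ and $h=\operatorname{diag}(e^{-3\lambda i})_{i=1}^n$. Consider the random matrix
\[
g=h\,e^{\xi}\,U_1\,h\,U_2 .
\]
Here $\xi$ is diagonal, $U_1-I$ is supported on the positions $(i,j)$ with $0<j-i<w$, and $U_2-I$ on those with $j-i\ge w$. The free entries $u_\alpha$ are independent, and $u_\alpha/\varepsilon_\alpha$ has density $\cos^2(\pi u/2)$ on $[-1,1]$. We take $\varepsilon_\alpha=\lambda$ in $\xi$, $\varepsilon_\alpha=1/(2w)$ in $U_1$ and $\varepsilon_\alpha=1/(2n)$ in $U_2$. Let $\mu_x$ be the law of $xg$.

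Both $U_1-I$ and $U_2-I$ have operator norm at most $1/2$, and $|U_1-I|\le n/(2w)\le n\lambda$. Either $U_2=I$, or $w<n$ and $|U_2-I|\le1/2\le n\lambda$. Since $d(I,h)\le3\lambda n^{3/2}$, we get $d(I,g)\le C\lambda n^{3/2}$. We choose $\lambda$ so that this bound equals $r$.

Let $Y=Y_0+Y_+$ with $Y_0$ diagonal and $Y_+$ strictly upper triangular, and put $W=e^{-\xi}h^{-1}Y_+he^{\xi}$. Then $|W|\le e^{-\lambda}|Y|$. Write $WU_1=N_1+N_2$, where $N_1$ contains the entries with $j-i<w$ and $N_2$ the others. Define a vector field $v$ in the variables $u_\alpha$ by
\[
\dot\xi=Y_0,\qquad \dot U_1=N_1,\qquad \dot U_2=h^{-1}U_1^{-1}N_2\,h\,U_2 .
\]
The derivative of $g$ along $v$ is $Yg$. Moreover, $|\dot U_1|\le Ce^{-\lambda}|Y|$ and $|\dot U_2|\le Ce^{-3\lambda w}e^{-\lambda}|Y|$.

Order the variables by increasing $j-i$. Then $v_\alpha$ depends only on variables that precede $u_\alpha$. If $p$ is the joint density, it follows that $\operatorname{div}(pv)=p\sum_\alpha v_\alpha\partial_\alpha\log p$, and that the terms of this sum are orthogonal in $L_2(p)$. Thus
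\[
\int|\operatorname{div}(pv)|\le C\Big(\sum_\alpha\frac{\mathbb E v_\alpha^2}{\varepsilon_\alpha^2}\Big)^{1/2}\le C\Big(\frac1\lambda+we^{-\lambda}+ne^{-3\lambda w}e^{-\lambda}\Big)|Y|\le\frac{C\log n}{\lambda}|Y| .
\]
Let $\gamma$ be the unit speed geodesic from $x$ to $y$, and let $\chi$ be a smooth function with $|\chi|\le1$. Integration by parts, with $Y=\gamma^{-1}\gamma'$, shows that the derivative of $s\mapsto\mathbb E\chi(\gamma(s)g)$ is at most $C(\log n)/\lambda$ in absolute value. This proves the lemma.
\end{proof}

\begin{theorem}\label{thm-upper}
Let $A\subseteq\PP_n$ be nonempty and let $Z$ be a Banach space. There is a linear operator $\alpha$ which assigns to each Lipschitz mapping $f:A\to Z$ an extension $\alpha(f):\PP_n\to\overline{\operatorname{co}}(f(A))$ with
\[
\Lip(\alpha(f))\le Cn^{3/2}\log n\;\Lip(f).
\]
The operator $\alpha$ is nonexpansive for the supremum distance.
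\end{theorem}

\begin{proof}
We may assume that $A$ is closed. Let $\kappa=n^{3/2}\log n$, let $\rho(x)=\dist(x,A)$ and let $P:\PP_n\to A$ be a Borel choice of a nearest point. Denote by $\mu^m_x$ the measures of Lemma \ref{lemma-kernel} for $r=2^m$. Put $\nu_x=\delta_x$ for $x\in A$, and
\[
\nu_x=\sum_{m\in\mathbb Z}\big(1-|\log_2\rho(x)-m|\big)_+\,P_*\mu^m_x\qquad\text{for }x\notin A .
\]
Then $\nu_x$ is a probability measure on $A\cap B(x,5\rho(x))$. Define $\alpha(f)(x)=\int f\,d\nu_x$. Only the Lipschitz estimate needs a proof.

Let $\Lip(f)\le1$. If $x\notin A$ and $y$ is close enough to $x$, then $\nu_x$ and $\nu_y$ are supported in $B(x,6\rho(x))$ and $\|\nu_x-\nu_y\|_{TV}\le C\kappa\,d(x,y)/\rho(x)$. Hence $\|\alpha(f)(x)-\alpha(f)(y)\|\le C\kappa\,d(x,y)$. The same bound follows for any two points joined by a geodesic that avoids $A$. For the other pairs we use the estimate $\|\alpha(f)(x)-f(a)\|\le6d(x,a)$, which holds for all $a\in A$.
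\end{proof}

\begin{remark}
By Kantorovich duality, $x\mapsto\nu_x$ is $C\kappa$-Lipschitz for the $1$-Wasserstein distance. Barycenters in a complete CAT$(0)$ space are nonexpansive for this distance and lie in the closed convex hull of the support \cite{Stu03}. So Theorem \ref{thm-upper}, apart from linearity, also holds for complete CAT$(0)$ targets.
\end{remark}

\section{Transferring extensions to finite graphs}\label{sect-transfer}

In a {\it weighted graph}, each edge $e$ carries a vector $w(e)\in\mathbb Z_{\ge0}^{n-1}$. Covers inherit the weights. A {\it $w$-layer} is a matrix
\[
I+\sum_{i\equiv\pi\ (\mathrm{mod}\ 2)}z_i\,t^{w_i}E_{i,i+1}\in\mathcal U,\qquad \pi\in\{0,1\},\ z_i\in\R .
\]
The matrix units in this sum have zero products with each other. In particular, the inverse of a layer is obtained by changing the signs of the $z_i$.

\begin{definition}
A potential on a weighted graph $H$ is a mapping $\varphi:V(H)\to\mathcal U$ such that $\varphi(a)^{-1}\varphi(b)$ is a $w(e)$-layer for every edge $e=ab$. For $a,b\in V(H)$ we set
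\[
\mathcal W_H(a,b)=\{\varphi(a)^{-1}\varphi(b):\varphi\text{ is a potential}\},\qquad D_H(a,b)=\sup_{g\in\mathcal W_H(a,b)}\ell(g).
\]
\end{definition}

Then $D_H$ is a pseudometric. It need not embed in $\PP_n$, because different pairs of points may need different potentials. However, on a cover with nilpotent deck group, one generic mapping dominates all potentials at once. This is enough to transfer extensions.

\begin{lemma}\label{lemma-transfer}
Let $H$ be a weighted graph, let $Z$ be a finite-dimensional normed space and let $K=\ee(\PP_n,Z)$. Suppose that $\emptyset\ne A\subseteq V(H)$ and that $f:A\to Z$ is nonexpansive for $D_H$. Then $f$ has an extension $F:V(H)\to Z$ with
\[
\|F(a)-F(b)\|\le2K|w(e)|\qquad\text{for every edge }e=ab .
\]
\end{lemma}

\begin{proof}
Orient the edges and choose real numbers $z_{e,i}$ that are algebraically independent over $\mathbb Q$. Put
\[
g_e=\Big(I+\sum_{i\text{ odd}}z_{e,i}t^{w_i(e)}E_{i,i+1}\Big)\Big(I+\sum_{i\text{ even}}z_{e,i}t^{w_i(e)}E_{i,i+1}\Big),
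\]
and attach $g_e^{-1}$ to the reversed edge. Each factor is block diagonal with blocks of size at most $2$, which gives $\ell(g_e)\le2|w(e)|$. Fix a vertex $o$. Let $\Omega$ be the countable set of pairs $(v,g)$, where $g$ is the product of the edge matrices along some walk from $o$ to $v$. We give $\Omega$ the pseudometric $\ell(g^{-1}g')$.

We claim that $\ell(g^{-1}g')\ge D_H(v,v')$ for $(v,g),(v',g')\in\Omega$. The matrix $g^{-1}g'$ is the product along a walk from $v$ to $v'$. The coefficient of a power of $t$ in one of its minors is an integer polynomial in the $z_{e,i}$, so it vanishes only if this polynomial is zero. Hence replacing the $z_{e,i}$ by other real numbers cannot increase any $m_q$. Given a potential $\varphi$, we can choose the new numbers so that $g_e$ becomes $\varphi(a)^{-1}\varphi(b)$ for each oriented edge $e=ab$. The product then becomes $\varphi(v)^{-1}\varphi(v')$, and the claim follows from (\ref{eq-major}).

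Let $\Omega_0\subseteq\Omega$ be a finite set containing a point over $A$. By the claim, for large $t$ the rule $g(t)\mapsto f(v)$, where $(v,g)\in\Omega_0$ and $v\in A$, defines a mapping on a subset of $\PP_n$ with Lipschitz constant at most $(1+o(1))/\log t$. We extend it to $\PP_n$, evaluate the extension at the points $g(t)$ with $(v,g)\in\Omega_0$, and let $t\to\infty$ along a subsequence. A diagonal argument over $\Omega_0$ gives a $K$-Lipschitz mapping $\widetilde F:\Omega\to Z$ with $\widetilde F(v,g)=f(v)$ for $v\in A$. It is bounded, since every point of $\Omega$ is within a fixed distance of a point over $A$.

The products along closed walks at $o$ form a subgroup $\Gamma$ of $\mathcal U$, and the fiber of $\Omega$ over a vertex is a coset $\Gamma g$. Being nilpotent, $\Gamma$ has a right invariant mean. Let $F(v)$ be the mean of $\gamma\mapsto\widetilde F(v,\gamma g)$. It does not depend on the choice of $g$ in the fiber, and it equals $f(v)$ for $v\in A$. For an oriented edge $e=ab$, the points $(a,\gamma g)$ and $(b,\gamma gg_e)$ are at distance $\ell(g_e)$. Hence $\|F(a)-F(b)\|\le K\ell(g_e)$.
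\end{proof}

Potentials lift to covers, so $D_{\widehat H}(y,y')\ge D_H(\bar y,\bar y')$. On the homology cover we can also glue two potentials.

\begin{lemma}\label{lemma-glue}
Let $y,y'\in V(\widehat H)$ and let $z$ be an endpoint of an edge $e\in S(y,y')$. Then
\[
\mathcal W_H(\bar y,z)\,\mathcal W_H(z,\bar y')\subseteq\mathcal W_{\widehat H}(y,y').
\]
In particular, $D_H(\bar y,z)\le D_{\widehat H}(y,y')$.
\end{lemma}

\begin{proof}
Let $\varphi_1,\varphi_2$ be potentials on $H$. After multiplying them on the left by constants, we have $\varphi_1(z)=\varphi_2(z)=I$. For $u\in V(\widehat H)$ put $\varphi(u)=\varphi_1(\bar u)$ if $e\notin S(y,u)$, and $\varphi(u)=\varphi_2(\bar u)$ otherwise. The rule changes only across lifts of $e$. Each such lift has an endpoint over $z$, where the two rules agree. So $\varphi$ is a potential, and $\varphi(y)^{-1}\varphi(y')=\varphi_1(\bar y)^{-1}\varphi_2(\bar y')$. For the last assertion take $\varphi_2$ constant.
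\end{proof}

\section{The lower bound for Banach space targets}\label{sect-lower}

In this section $n$ is large. Put $\delta=1/16$, and choose $R=2^s$ with $\delta n/8<R\le\delta n/4$. Let
\[
T=Rn,\qquad \sigma=\lfloor\delta^2n^{3/2}/32\rfloor,\qquad k=\lceil\log_2(8\sigma)\rceil,\qquad \rho_j=2^j\sigma .
\]
Fix a $3$-regular graph $G$ of girth greater than $4T+1$ (see \cite{ErdSac63}), with graph distance $d_G$.

\begin{lemma}\label{lemma-colors}
The edges of $G$ can be colored with $1,\dots,n-1$ so that every path with $n$ edges has at least $\delta n$ colors.
\end{lemma}

\begin{proof}
Color the edges independently and uniformly. A given path has fewer than $\delta n$ colors with probability at most $2^n(2\delta)^n=4^{-n}$. It shares an edge with at most $n^22^n$ paths of the same length. For large $n$ the Lov\'asz local lemma applies.
\end{proof}

Let $Q_0$ be the Cartesian product of $k+1$ copies of $G$, with coordinates numbered $0,\dots,k$. An edge of $Q_0$ has {\it level} $j$ if it changes the $j$-th coordinate. If the corresponding edge of $G$ has color $i$, we give it the weight $w$ with $w_i=2^j$ and all other entries $0$. Let $Q_{m+1}=\widehat{Q_m}$. Levels and colors lift to these covers. For a vertex $x$ of $Q_m$ we denote by $x_j\in V(G)$ the $j$-th coordinate of its image in $Q_0$.

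For $J\subseteq\{1,\dots,n-1\}$ and an integer $\pi$, consider the layer
\[
L_j(J,\pi)=I+\sum_{i\equiv\pi,\ i\in J}t^{2^j}E_{i,i+1}+\sum_{i\equiv\pi,\ i\notin J}E_{i,i+1},
\]
where the congruences are modulo $2$.

\begin{lemma}\label{lemma-layers}
Let $1\le M<n$, and let $P$ be a nonempty set of integers $p\equiv\pi$ in $\{1,\dots,n-M\}$. Then $g=L_j(J_1,\pi)L_j(J_2,\pi+1)\cdots L_j(J_M,\pi+M-1)$ satisfies
\[
\ell(g)\ge\frac{2^j}{\sqrt n}\,\#\{(p,r):p\in P,\ 1\le r\le M,\ p+r-1\in J_r\}.
\]
\end{lemma}

\begin{proof}
Expand the minor of $g$ with rows $P$ and columns $P+M$ by the Cauchy--Binet formula. All minors of the layers have nonnegative coefficients, so there is no cancellation. The submatrix of the $r$-th layer with rows $P+r-1$ and columns $P+r$ is diagonal, and its determinant has degree $2^j\,\#((P+r-1)\cap J_r)$. Now apply (\ref{eq-minor}).
\end{proof}

The next lemma is the source of the exponent $3/2$.

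\begin{lemma}\label{lemma-far}
If $a,b\in V(Q_{s+1})$ and $d_G(a_j,b_j)\ge T$, then $D_{Q_{s+1}}(a,b)\ge\rho_j$.
\end{lemma}

\begin{proof}
We first prove the following by induction on $m\ge0$. If $a,b\in V(Q_{m+1})$ and $d_G(a_j,b_j)\ge2^mn$, then there are sets $J_1,\dots,J_{2^m}$, each of size at least $\delta n$, such that
\[
L_j(J_1,\pi_1)\cdots L_j(J_{2^m},\pi_{2^m})\in\mathcal W_{Q_{m+1}}(a,b)\qquad\text{for all }\pi_1,\dots,\pi_{2^m}.
\]

Let $m=0$. The set $S(a,b)$ contains a path in $Q_0$ from $\bar a$ to $\bar b$. Its $j$-th coordinate is a walk in $G$ which contains a path with $n$ edges. By Lemma \ref{lemma-colors}, the set $J$ of colors of the level $j$ edges of $S(a,b)$ has at least $\delta n$ elements. For each $i\in\{1,\dots,n-1\}$ choose a level $j$ edge $e_i\in S(a,b)$, of color $i$ if $i\in J$. Then
\[
\varphi(u)=I+\sum_{i\equiv\pi,\ e_i\in S(a,u)}t^{w_i(e_i)}E_{i,i+1}
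\]
is a potential on $Q_1$ with $\varphi(a)=I$ and $\varphi(b)=L_j(J,\pi)$.

Let $m\ge1$. A path from $\bar a$ to $\bar b$ in $S(a,b)$ has a vertex $z\in V(Q_m)$ with $d_G(a_j,z_j)=2^{m-1}n$, and then $d_G(z_j,b_j)\ge2^{m-1}n$. Apply the inductive hypothesis to $(\bar a,z)$ and $(z,\bar b)$, and use Lemma \ref{lemma-glue}. This completes the induction.

Take $m=s$. For each $r\le R$, at least $\delta n-R\ge\delta n/2$ elements of $J_r$ have the form $p+r-1$ with $1\le p\le n-R$. One of the two parities of $p$ therefore accounts for at least $R\delta n/4\ge\delta^2n^2/32$ such pairs $(p,r)$. Lemma \ref{lemma-layers} with $M=R$ finishes the proof.
\end{proof}

For $0\le j\le k$ put $H_j=Q_{s+1+j}$, and let $V=V(H_k)$. We write $D_j$ for $D_{H_j}$, and we apply it to vertices of higher covers by projecting them. Thus $D_0\le D_1\le\dots\le D_k$, and by Lemma \ref{lemma-far},
\begin{equation}\label{eq-near}
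D_0(a,b)<\rho_j\quad\Longrightarrow\quad d_G(a_j,b_j)<T .
\end{equation}
We equip $V$ with the metric
\[
D(x,y)=\max\{D_k(x,y),\sigma\}\qquad(x\ne y).
\]
Lipschitz constants of functions on $V$ refer to $D$.

An extension may average the data at any scale, and we must rule out all scales. To this end we split a bump function around each point into pieces, one for each level. Let $\mathcal C_j(x)\subseteq V$ be the component of $x$ in the subgraph formed by the level $j$ edges, with $\mathcal C_{k+1}(x)=\{x\}$. Let $\theta$ be the continuous function equal to $1$ on $[0,1/2]$, to $0$ on $[1,\infty)$, and affine in between. For $x\in V$ and $0\le j\le k$ define
\[
B_j^x(y)=\theta\Big(\frac{D_j(y,\mathcal C_{j+1}(x))}{\rho_j}\Big),\qquad g_j^x=B_k^xB_{k-1}^x\cdots B_j^x\,(1-B_{j-1}^x),
\]
where $B^x_{-1}=0$. Since $\Lip(B^x_j)\le2/\rho_j$, we have
\begin{equation}\label{eq-pieces}
0\le g^x_j\le1,\qquad \Lip(g^x_j)\le8/\rho_j,\qquad \sum_{j=0}^kg^x_j=B^x_k .
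\end{equation}

For a fixed $y$, the points $x$ of a level $j$ component at which $g_j^x(y)\ne0$ lie over a ball of $G$. The homology cover lets us choose the center of this ball so that it does not move when $y$ is perturbed.

\begin{lemma}\label{lemma-center}
Let $\mathcal C$ be a component of the level $j$ edges of $H_k$. There is a mapping $\omega:V\to V(G)$ such that, whenever $x\in\mathcal C$ and $g^x_j(y)\ne0$,
\begin{itemize}
\item[(i)] $d_G(x_j,\omega(y))<T$;
\item[(ii)] $\omega(y')=\omega(y)$ for all $y'$ with $D(y,y')\le\rho_j/4$.
\end{itemize}
\end{lemma}

\begin{proof}
If $g^x_j(y)\ne0$, there is $x'\in\mathcal C_{j+1}(x)$ with $D_j(x',y)<\rho_j$. Note that $x'_j=x_j$. For $j=0$ take $\omega(y)=y_0$. Then (i) follows from (\ref{eq-near}), and (ii) holds because $V$ is $\sigma$-separated.

Let $j\ge1$. We use a bar for the projection to $H_{j-1}$. For $a,b\in V$ we denote by $S(a,b)\subseteq E(H_{j-1})$ the set determined by their images in $H_j$. Let $\mathcal E$ be the set of level $j$ edges of the component $\overline{\mathcal C}$. For $x\in\mathcal C$ and $y\in V$ put
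\[
O(y)=\partial\big(S(x,y)\cap\mathcal E\big)+\bar x .
\]
This set does not depend on $x\in\mathcal C$. Indeed, if $x''\in\mathcal C$, then $S(x,x'')\subseteq\mathcal E$ and $\partial S(x,x'')=\bar x+\bar x''$. It has an odd number of elements, so it is nonempty. Let $z$ be its first element in a fixed ordering of $V(H_{j-1})$, and put $\omega(y)=z_j$.

We prove (i). The set $S(x,x')$ has no edge of level $j$, so $S(x,y)\cap\mathcal E\subseteq S(x',y)$. Hence either $z=\bar x$, and there is nothing to prove, or $z$ is an endpoint of an edge of $S(x',y)$. In the second case Lemma \ref{lemma-glue} gives $D_{j-1}(x',z)\le D_j(x',y)<\rho_j$, and (\ref{eq-near}) applies.

We prove (ii). Since $B^x_{j-1}(y)\ne1$, we have $D_{j-1}(y,\mathcal C)>\rho_{j-1}/2=\rho_j/4$. By Lemma \ref{lemma-glue}, all endpoints of edges of $S(y,y')$ are within $D_{j-1}$-distance $D_j(y,y')\le\rho_j/4$ of $y$. So $S(y,y')\cap\mathcal E=\emptyset$, and $O(y')=O(y)$.
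\end{proof}

We can now write each piece, up to a negligible error, as the divergence of a flow of Lipschitz functions. The notation $x\sim_jx'$ means that $xx'$ is a level $j$ edge of $H_k$.

\begin{lemma}\label{lemma-flow}
Fix $0\le j\le k$. There are functions $\psi_{xx'}=-\psi_{x'x}$ on $V$, for $x\sim_jx'$, and functions $r^x:V\to[0,2^{-T}]$, for $x\in V$, such that
\[
g^x_j=r^x+\sum_{x'\sim_jx}\psi_{xx'}\qquad\text{and}\qquad\Lip(\psi_{xx'})\le8/\rho_j .
\]
\end{lemma}

\begin{proof}
We work in one component $\mathcal C$, with $\omega$ as in Lemma \ref{lemma-center}. The mapping $x\mapsto x_j$ makes $\mathcal C$ a cover of $G$. Fix $y\in V$, and call $d_G(x_j,\omega(y))$ the depth of $x\in\mathcal C$. By the assumption on the girth, a vertex of depth between $1$ and $2T$ has exactly one neighbor of smaller depth, its parent $x^-$. A vertex of depth $0$ has three children, and a vertex of depth between $1$ and $2T-1$ has two. Define
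\[
h(x)=\tfrac13\,g^x_j(y)\ \text{ at depth }0,\qquad h(x)=\tfrac12\big(h(x^-)+g^x_j(y)\big)\ \text{ at depths }1,\dots,2T-1 .
\]
If $x$ has depth less than $2T$ and $x'$ is a child of $x$, put $\psi_{xx'}(y)=-\psi_{x'x}(y)=h(x)$. On the other edges put $\psi_{xx'}(y)=0$. Let $r^x(y)=h(x^-)$ if $x$ has depth $2T$, and $r^x(y)=0$ otherwise.

By Lemma \ref{lemma-center}(i), $g^x_j(y)=0$ at all depths from $T$ on. The stated identity follows. Also $0\le h\le1$, and $h$ is halved at each of the depths $T,\dots,2T-1$. So $0\le r^x\le2^{-T}$.

Each $\psi_{xx'}(y)$ is a linear combination of the numbers $g^u_j(y)$, $u\in\mathcal C$. The coefficients depend on $y$ only through $\omega(y)$, and their absolute values have sum at most $1$. Let $y,y'\in V$. If $\omega(y)=\omega(y')$, the Lipschitz estimate follows from (\ref{eq-pieces}). If $D(y,y')>\rho_j/4$, it follows from $|\psi_{xx'}|\le1$. In the remaining case, Lemma \ref{lemma-center}(ii) shows that $g^u_j(y)=g^u_j(y')=0$ for all $u\in\mathcal C$, so $\psi_{xx'}$ vanishes at both points.
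\end{proof}

We come to the main result.

\begin{theorem}\label{thm-main}
For every $n\ge2$ there is a finite-dimensional normed space $Z$ with $\ee(\PP_n,Z)\ge cn^{3/2}/\log n$. Consequently,
\[
c\,\frac{n^{3/2}}{\log n}\le\ee(\PP_n)\le Cn^{3/2}\log n .
\]
\end{theorem}

\begin{proof}
The upper bound is Theorem \ref{thm-upper}. For the lower bound we may assume that $n$ is large. Fix $o\in V$, and let $Z$ be the dual of the space of functions on $(V,D)$ that vanish at $o$, normed by $\Lip$. The evaluation functionals satisfy $\|\delta_x-\delta_y\|\le D(x,y)$. Let $K=\ee(\PP_n,Z)$. We may assume that $K\le\sigma$.

Form a graph $H$ by attaching to each vertex $x$ of $H_k$ a new leaf $x^*$, through an edge of weight $(\sigma,0,\dots,0)$. Potentials on $H_k$ extend to $H$ by $\varphi(x^*)=\varphi(x)$. The mapping equal to $I+t^\sigma E_{1,2}$ at one leaf and to $I$ elsewhere is also a potential. Hence $D_H(x^*,y^*)\ge D(x,y)$, and $x^*\mapsto\delta_x$ is nonexpansive. Let $F$ be the extension given by Lemma \ref{lemma-transfer}. For $x\in V$ and $\phi:V\to\R$ put $F_x(\phi)=\phi(o)+\langle F(x),\phi-\phi(o)\rangle$. These functionals are linear, and
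\begin{align}
|F_x(\phi)-\phi(x)|&\le2K\sigma\Lip(\phi),\label{eq-leaf}\\
|F_x(\phi)-F_{x'}(\phi)|&\le2K2^j\Lip(\phi)\qquad\text{if }x\sim_jx'.\label{eq-edge}
\end{align}
Since $B^x_k(x)=1$, inequality (\ref{eq-leaf}) and the choice of $k$ give
\[
F_x(B^x_k)\ge1-4K/2^k\ge1/2\qquad\text{for all }x\in V .
\]

Fix $j$ and apply Lemma \ref{lemma-flow}. Since $V$ is $\sigma$-separated, $\Lip(r^x)\le2^{-T}/\sigma$. So $|F_x(r^x)|\le2^{-T}(1+2K)$ by (\ref{eq-leaf}). There are $\frac32\#V$ edges of level $j$. Summing over these unordered edges and using (\ref{eq-edge}), we get
\begin{align*}
\frac1{\#V}\sum_{x\in V}F_x(g^x_j)&\le2^{-T}(1+2K)+\frac1{\#V}\sum_{\{x,x'\}:\,x\sim_jx'}(F_x-F_{x'})(\psi_{xx'})\\
&\le2^{-T}(1+2\sigma)+\frac{24K}{\sigma}.
\end{align*}
We add these inequalities for $j=0,\dots,k$. By (\ref{eq-pieces}),
\[
\frac12\le(k+1)\Big(2^{-T}(1+2\sigma)+\frac{24K}\sigma\Big).
\]
For large $n$ we have $(k+1)2^{-T}(1+2\sigma)\le1/4$. Therefore $K\ge\sigma/(96(k+1))\ge cn^{3/2}/\log n$.
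\end{proof}

\begin{corollary}
There is a set $A\subseteq\PP_n$ such that every linear operator extending real-valued Lipschitz functions from $A$ to $\PP_n$ has norm at least $cn^{3/2}/\log n$ with respect to the Lipschitz seminorms.
\end{corollary}

\begin{proof}
Apply such an operator to the coordinates of a mapping with values in the space $Z$ of Theorem \ref{thm-main}. The result commutes with the linear functionals on $Z$. So the Lipschitz constant grows at most by the norm of the operator.
\end{proof}

\begin{remark}
Only matrices of determinant $1$ occur in Lemma \ref{lemma-transfer}, so Theorem \ref{thm-main} also holds for $SL_n(\R)/SO(n)$. Every classical irreducible symmetric space $X$ of noncompact type and rank $r\ge2$ contains a rescaled totally geodesic copy of $SL_r(\R)/SO(r)$, and the exceptional ones have rank at most $8$. Thus $\ee(X)\ge cr^{3/2}/\log r$ for all of them. The exponent is sharp whenever $X$ is totally geodesic in $\PP_n$ with $n\le Cr$, as is the case for the Siegel upper half-space.
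\end{remark}

\section{Mappings with values in a Hilbert space}\label{sect-hilbert}

The sectional curvatures of $\PP_n$ are bounded independently of $n$. One might therefore hope for a version of the theorem of Lang and Schroeder, with CAT$(0)$ targets and an absolute constant. Lemma \ref{lemma-transfer} shows that there is none, even for flat targets. The proof imitates inside $\PP_n$ the linearization argument of Johnson and Lindenstrauss \cite{JohLin84}. We use Kashin's theorem \cite{Kas77}: there is a subspace $Z\subseteq\R^n$ of dimension $m\ge n/2$ on which $\|z\|_1\ge c\sqrt n\,|z|$.

\begin{theorem}
For every $n\ge2$ we have $\ee(\PP_n,\ell_2)\ge c\sqrt n/\log n$.
\end{theorem}

\begin{proof}
Give Kashin's subspace $Z$ the Euclidean norm, and let $K=\ee(\PP_n,Z)\le\ee(\PP_n,\ell_2)$. Now put $k=\lceil\log_2(5\sqrt n)\rceil$. Let $H$ be the Cartesian product of $k+1$ copies of the grid $\{-16n,\dots,16n\}^n$, with vertices $x=(x_0,\dots,x_k)$. An edge that changes $x_j$ gets the weight $(2^j,\dots,2^j)$.

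Let $M=\lfloor n/2\rfloor$ and $J=\{1,\dots,n-1\}$. For a vertex $x$ and an index $j$, the formula
\[
\varphi(u)=L_j(J,1)L_j(J,2)\cdots L_j\big(J,\min\{\|u_j-x_j\|_1,M\}\big)
\]
defines a potential, the empty product being $I$. Lemma \ref{lemma-layers} thus gives
\begin{equation}\label{eq-grid}
\|x_j-x'_j\|_1\ge n\quad\Longrightarrow\quad D_H(x,x')\ge c\,2^jn^{3/2}.
\end{equation}

Let $B$ be the Euclidean ball of radius $14n$ around $0$ in $Z$. Let $N$ be a maximal subset of $B$ that is $3n$-separated for $\|\cdot\|_1$. For $z\in N$, put $f(x)=z$ at all vertices $x$ such that $\|2^jx_j-z\|_\infty\le2^j$ for every $j$. Suppose that $x,x'$ correspond to distinct points $z,z'\in N$. There is $0\le j\le k$ with $3n2^j\le\|z-z'\|_1<6n2^j$. Then $\|x_j-x'_j\|_1\ge n$, and by (\ref{eq-grid}),
\[
D_H(x,x')\ge c\sqrt n\,\|z-z'\|_1\ge cn|z-z'| .
\]
So $f$ is well defined and $C/n$-Lipschitz. By Lemma \ref{lemma-transfer}, it has an extension $F$ which changes by at most $CK2^j/\sqrt n$ along each edge that changes $x_j$.

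Let $U_0,\dots,U_k$ be uniformly distributed in $[0,1)^n$. For $z\in[-15n,15n]^n$ define
\[
\Phi(z)=\mathbb E\,F\big(\lfloor z+U_0\rfloor,\lfloor2^{-1}z+U_1\rfloor,\dots,\lfloor2^{-k}z+U_k\rfloor\big)\in Z .
\]
The expected $\ell_1$-distance between the $j$-th arguments for $z$ and $z'$ is $2^{-j}\|z-z'\|_1$. Hence $|\Phi(z)-\Phi(z')|\le\Lambda\|z-z'\|_1$ with $\Lambda=C(k+1)K/\sqrt n$. Also $\Phi(z)=z$ for $z\in N$. It suffices to prove that $\Lambda\ge1/4$, and we may assume that $\Lambda\le1$.

Then $|\Phi(z)-z|\le6n$ on $B$. After convolution in $\R^n$ with a smooth density of small support, $\Phi$ is smooth near $B$, has the same Lipschitz bound, and satisfies $|\Phi(z)-z|\le7n$ on $B$. By the divergence theorem in $Z$, the average over $B$ of the trace of $D\Phi|_Z$ is at least $m/2$. Since $\Phi$ takes values in $Z$, this trace equals $\sum_{i=1}^n\partial_i\Phi_i$, which is at most $n\Lambda$. Thus $\Lambda\ge m/(2n)\ge1/4$.
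\end{proof}

\end{document}
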